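# Which pro-$p$ Iwahori–Hecke modules come from representations?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a tamely ramified reductive group over a local field of characteristic $p$, with pro-$p$ Iwahori subgroup $I$ and Hecke algebra $H$. We prove that every $H$-module is, functorially, the space of $I$-invariants of a smooth representation. With mod $p$ coefficients, every simple module is the space of $I$-invariants of an irreducible admissible representation. We deduce that for $p\ge5$ every reductive group over a local function field has supercuspidal mod $p$ representations.

Over $p$-adic fields the realization theorem is false. The hypothesis (sur) of Ollivier and Schneider fails for $\mathrm{GL}_n$ for all $n\ge3$. For $p\ge 11$, half of the regular supersingular modules of $\mathrm{SL}_3(\mathbb Q_p)$ embed in no representation. There are also irreducible $p$-adic representations with integral Hecke modules but no invariant norm.

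## 1. Introduction

Let $F$ be a nonarchimedean local field with ring of integers $\mathcal O$, uniformizer $\varpi$, and residue field $\mathbb F_q$ of characteristic $p$. Let $G=\mathbf G(F)$ with $\mathbf G$ connected reductive, and let $I\subset G$ be a pro-$p$ Iwahori subgroup.

For a commutative ring $R$ put $\mathbf X=R[G/I]$ and $H=R[I\backslash G/I]$. The double coset $T_w=IwI$ acts on $V^I$, for a smooth representation $V$, and on $\mathbf X$ by
$$T_wv=\sum_{x\in IwI/I}xv,\qquad [g]\,T_w=\sum_{x\in IwI/I}[gx].$$
Let $\mathrm{Mod}^I(G)$ be the category of smooth representations generated by their $I$-invariants. Throughout, $k$ is a field of characteristic $p$.

### What was known

**Realizing modules.** Over $k$, the functor $V\mapsto V^I$ is an equivalence $\mathrm{Mod}^I(G)\to\mathrm{Mod}(H)$ for $\mathrm{GL}_2(\mathbb Q_p)$ and $\mathrm{SL}_2(\mathbb Q_p)$ [O, Kz1, OS]. It is not an equivalence for split nontoral $\mathbf G$ when $F\ne\mathbb Q_p$ and $p>7$ [Kz2].

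For split groups, Ollivier and Schneider [OS] embed a torsionfree class of $H$-modules into $\mathrm{Mod}^I(G)$ under the hypothesis

> **(sur)** $H=\mathbf X^I$ is a direct summand of the right $H$-module $\mathbf X$.

They prove (sur) for $\mathrm{SL}_2$, $\mathrm{PGL}_2$ and $\mathrm{GL}_2$. For $\mathrm{SL}_2(F)$ with $F\neq\mathbb Q_p$, $p\ne2$ and $\mathbb F_q\subset k$, their class contains no nonzero supersingular module. In higher rank, embeddings are known for modules of principal series type [A] and for Gorenstein projective modules [DK]. Neither class contains a simple supersingular module.

**Supercuspidal representations.** Irreducible admissible $k$-representations are classified in terms of supercuspidal ones [AHHV1, HV]. Whether these exist is Question 3 of [AHHV2]. Herzig, Kozioł and Vignéras [HKV] proved that they do when $\operatorname{char}F=0$. They expect the same when $\operatorname{char}F=p$, and record $\mathrm{GL}_2$ [Pa] as the only known nontrivial case. Their proof uses cocompact lattices and the admissibility of quotients, which are not available in characteristic $p$.

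**Integrality.** Vignéras [V1] proved that a tamely ramified $p$-adic principal series of $\mathrm{GL}_2(F)$ is integral when its Hecke module is. Dat [D] classified, for general $G$, the *locally integral* representations: those whose invariants under each compact open subgroup have a Hecke-stable lattice.

### What is new

Call $\mathbf G$ *tame* if it splits over a tamely ramified extension of $F$.

**Theorem A.** *Let $\operatorname{char}F=p$, let $\mathbf G$ be tame, and let $R$ be any commutative ring.*

1. *Hypothesis (sur) holds.*
2. *There is a fully faithful functor $\pi:\mathrm{Mod}(H)\to\mathrm{Mod}^I(G)$ with a natural isomorphism $\pi(M)^I\cong M$.*
3. *If $R=k$ and $M$ is simple, then $\pi(M)$ is irreducible and admissible. It is supercuspidal if and only if $M$ is supersingular.*

Write the simply connected cover of the derived group as $\mathbf G^{\rm sc}=\prod_i\mathrm{Res}_{F_i/F}\mathbf G_i$, with each $\mathbf G_i$ absolutely almost simple.

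**Theorem B.** *Let $\operatorname{char}F=p$, and suppose that each $\mathbf G_i$ is tame over $F_i$. This is automatic if $p\geq5$. Then $G$ has an irreducible admissible supercuspidal representation over every field of characteristic $p$.*

Let $E/\mathbb Q_p$ be a finite extension, with ring of integers $\mathcal O_E$ and uniformizer $\varpi_E$.

**Theorem C.** *Let $\operatorname{char}F=p$ and let $\mathbf G$ be tame. Let $\Pi$ be an admissible $E$-representation generated by $\Pi^I$. Then $\Pi$ has an invariant norm if and only if $\Pi^I$ has a Hecke-stable lattice $M$. The norm can be chosen so that its unit ball $\Pi^0$ satisfies $(\Pi^0)^I=M$ and $(\Pi^0/\varpi_E)^I=M/\varpi_E$.*

Over $p$-adic fields, the analogues of Theorems A and C are false.

**Theorem D.** *Let $F/\mathbb Q_p$ be finite and $G=\mathrm{GL}_n(F)$ with $n\ge3$.*

1. *Some finite-dimensional $H$-module over $k$ embeds in $V^I$ for no smooth representation $V$. In particular (sur) fails.*
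2. *There is $\varepsilon>0$ such that, for $0<v_p(c)<\varepsilon$, the irreducible degenerate principal series $\Pi_c$ of §5.2 is locally integral but has no invariant norm.*

Combined with [OS], this shows that **(sur) holds for $\mathrm{GL}_n(F)$ over $k$ if and only if $n\le2$ or $\operatorname{char}F=p$.** The representations $\Pi_c$ are not generic, so part 2 does not contradict the Breuil–Schneider conjecture.

**Theorem E.**

1. *For $\mathrm{GL}_n(\mathbb Q_p)$ with $n\geq3$ there is a simple supersingular module $M$ with $\mathbf X\otimes_HM=0$. In Theorem D one can then take $\varepsilon=1$.*
2. *For $\mathrm{SL}_3(\mathbb Q_p)$, the regular supersingular characters $\chi_a$ of $H$ (§6.2) are indexed by triples $1\le a_0,a_1,a_2\le p-2$ with sum $p-1$ or $2(p-1)$. If the sum is $p-1$ and $\max a_i\ge3$, then $\mathbf X\otimes_H\chi_a=0$. For $p\ge11$ this applies to exactly half of these characters.*

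The existence of supercuspidal representations for wildly ramified simple groups in characteristic $2$ and $3$ is not settled here.

**Sources of the ideas.** Theorem A rests on the fact that automorphic forms on $\mathbb P^1$ with Iwahori level at $0$ and $\infty$ form the regular bimodule of the Hecke algebra. This is well known for split groups and complex coefficients (compare [Pr]). The axioms of §2 are modelled on the refined Tits systems of Kac and Peterson, and Theorem A is an analogue of a theorem of Cabanes for finite groups. Lemma 5.1 adapts Arsovski's argument for the $p$-adic Kakeya conjecture [Ar].

## 2. The realization functor

We recall standard facts from [V2, I]. Write ${}^gY=gYg^{-1}$. Let $J\supset I$ be the Iwahori subgroup. Let $N$ be the normalizer of a maximal split torus whose apartment contains the alcove of $J$, and put $W(1)=N/(N\cap I)$. Then $G=\bigsqcup_{w\in W(1)}IwI$.

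The group $W(1)$ has a length function $\ell$. Elements of length zero normalize $I$ and include representatives of $J/I$. Call $s\in W(1)$ *simple* if it lifts a simple affine reflection. Then $P_s=J\sqcup IsJ$ is a group and $s^{-1}J=sJ$.

Every $w$ is a product $\omega s_1\cdots s_{\ell(w)}$ with $\ell(\omega)=0$ and the $s_i$ simple. We have $\ell(ws)=\ell(w)\pm1$. If $\ell(ws)>\ell(w)$, then
$$T_{ws}=T_wT_s,\qquad I\cap{}^{ws}I\subset{}^wI.\tag{1}$$
The inclusion holds because an element fixing two alcoves fixes every minimal gallery between them.

**Definition.** An *opposite pair* consists of subgroups $\Gamma\subset G$ and $\mathcal N\subset N$ such that:

- **(O1)** $\mathcal N\to W(1)$ is bijective.
- **(O2)** $\Gamma\cap I=1$, and $Y=(Y\cap\Gamma)(Y\cap I)$ whenever $Y={}^w\Gamma$ or $Y={}^wI$ with $w\in\mathcal N$.
- **(O3)** The double cosets $\Gamma wI$, for $w\in\mathcal N$, are distinct.

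Since $\Gamma\cap I=1$, factorizations in $\Gamma I$ are unique. Fix an opposite pair for the rest of this section.

**Lemma 2.1.** *If $w,s\in\mathcal N$ with $s$ simple and $\ell(ws)>\ell(w)$, then $wP_s\subset wsJ\cup\Gamma wJ$.*

*Proof.* By (O2),
$$P_s=sP_s=sJ\sqcup({}^sI)J=sJ\sqcup(\Gamma\cap{}^sI)J.$$
So it suffices to show that ${}^w\Gamma\cap{}^{ws}I\subset\Gamma$. Let $y$ lie in this intersection. Apply (O2) to both groups and use uniqueness. This gives $y=\gamma i$ with $\gamma\in\Gamma$ and $i\in{}^w\Gamma\cap{}^{ws}I\cap I$. By (1), $i\in{}^w\Gamma\cap{}^wI=1$. ∎

Let $D=R[\Gamma\backslash G/I]$, a quotient of the right $H$-module $\mathbf X$. Write $\langle g\rangle$ for the class of $g$.

**Lemma 2.2.** *The $H$-module $D$ is free with basis $\langle1\rangle$.*

*Proof.* Let $w,s\in \mathcal N$ with $s$ simple. Applying Lemma 2.1 to the shorter of $w$ and $ws^{-1}$ gives
$$wP_s\subset\Gamma wJ\cup\Gamma wsJ.\tag{2}$$
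Hence $\Gamma\mathcal NI$ is stable under right multiplication by each $P_s$. It is also stable under $I$ and the elements of length zero, so it equals $G$. By (O3), the $\langle w\rangle$ with $w\in\mathcal N$ form an $R$-basis of $D$.

Let $D_m$ be the span of the $\langle w\rangle$ with $\ell(w)\le m$. By (2), $D_mT_s\subset D_{m+1}$. The only coset in $IsI/I$ contained in $sJ$ is $sI$. So when $\ell(ws)>\ell(w)$, Lemma 2.1 gives
$$\langle w\rangle T_s\equiv\langle ws\rangle\pmod{D_{\ell(w)}}.$$
Also $\langle1\rangle T_\omega=\langle\omega\rangle$ when $\ell(\omega)=0$. By induction, $\langle1\rangle T_w\equiv\langle w\rangle \pmod{D_{\ell(w)-1}}$ for all $w$. Thus $h\mapsto\langle1\rangle h$ is unitriangular, hence bijective. ∎

**Lemma 2.3.** *For $w\in\mathcal N$, the set $S_w=w\Gamma\cap Iw$ is a system of representatives both for $IwI/I$ and for $\Gamma\backslash\Gamma w\Gamma$. In particular it is finite.*

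*Proof.* By (O2),
$$IwI=w({}^{w^{-1}}I)I=w({}^{w^{-1}}I\cap\Gamma)I=S_wI,$$
$$\Gamma w\Gamma=\Gamma({}^w\Gamma)w=\Gamma({}^w\Gamma\cap I)w=\Gamma S_w.$$
For $x,y\in S_w$ we have $x^{-1}y\in\Gamma$ and $xy^{-1}\in I$. Since $\Gamma\cap I=1$, distinct elements of $S_w$ give distinct cosets on either side. ∎

Define $r:G\to H$ by $\langle g\rangle=\langle1\rangle r(g)$. Then $r(1)=1$, and $r$ is left $\Gamma$-invariant and right $I$-invariant. We claim that
$$\sum_{x\in S_w}r(gx)=r(g)\,T_w,\qquad\sum_{x\in S_w}r(xg)=T_w\,r(g).\tag{3}$$

The first identity is the definition of the action of $H$ on $D$. For the second, Lemma 2.3 shows that $\theta_w\langle g\rangle=\sum_{x\in S_w}\langle xg\rangle$ is a well-defined endomorphism of $D$, namely the Hecke operator of $\Gamma w\Gamma$. It commutes with the right action of $H$. By Lemma 2.3 again, $\theta_w\langle1\rangle=\langle1\rangle T_w$. Therefore
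$$\theta_w\langle g\rangle=(\theta_w\langle1\rangle)\,r(g)=\langle1\rangle\, T_w\,r(g),$$
which proves the claim.

For a left $H$-module $M$, let $\mathcal V(M)$ be the module of functions $f:\Gamma\backslash G\to M$ that are right invariant under some open subgroup and satisfy
$$\sum_{x\in S_w}f(xg)=T_wf(g)\qquad(w\in\mathcal N,\ g\in G).$$
It is a smooth representation of $G$ under right translation, and is functorial in $M$.

**Theorem 2.4.** *Suppose that $G$ has an opposite pair. Then (sur) holds, and $f\mapsto f(1)$ is an isomorphism of $H$-modules $\mathcal V(M)^I\to M$.*

*Proof.* The map $[g]\mapsto r(g)$ is an $H$-linear retraction of $\mathbf X$ onto $H$. This is (sur).

For $m\in M$ put $f_m(g)=r(g)m$. By (3), $f_m\in\mathcal V(M)^I$ and $T_wf_m=f_{T_wm}$. Clearly $f_m(1)=m$.

It remains to show that $f\in\mathcal V(M)^I$ vanishes if $f(1)=0$. View $f$ as a linear map $D\to M$. Its value on $\langle1\rangle T_w$ is $\sum_{x\in S_w}f(x)=T_wf(1)=0$. These elements span $D$ by Lemma 2.2. ∎

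## 3. Existence of opposite pairs

**Proposition 3.1.** *If $F=\mathbb F_q((t))$ and $\mathbf G$ is tame, then $G$ has an opposite pair.*

*Proof.* Put $\kappa=\overline{\mathbb F}_q$ and $\breve F=\kappa((t))$. Choose $F'=\kappa((u))$, with $u^e=t$ and $p\nmid e$, over which $\mathbf G$ splits. We construct a pair over $F'$ and descend it twice.

**Step 1: the split group.** Let $\mathbf G_0$ be the pinned split form of $\mathbf G$ over $\mathbb F_q$, with torus $\mathbf T$, normalizer $\mathbf N$, and maximal unipotent subgroups $\mathbf U^\pm$. Define:

- $I_0$, the preimage of $\mathbf U^+(\kappa)$ in $\mathbf G_0(\kappa[[u]])$;
- $\Gamma_0$, the preimage of $\mathbf U^-(\kappa)$ in $\mathbf G_0(\kappa[u^{-1}])$ under $u^{-1}\mapsto0$;
- $\mathcal N_0=\mathbf N(\kappa[u^{\pm1}])$, and its analogue $\mathcal N_0^{\rm ad}$ for the adjoint group.

Axiom (O1) follows from
$$\mathbf N(F')=(\mathbf T(F')\cap I_0)\rtimes\mathcal N_0.\tag{4}$$
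Also $\Gamma_0\cap I_0=\mathbf U^-(\kappa)\cap\mathbf U^+(\kappa)=1$.

We check the factorizations in (O2) for all $w\in\mathcal N_0^{\rm ad}$. For an affine root $a=\alpha+m$, let $U_a=\{x_\alpha(cu^m):c\in\kappa\}$. It lies in $I_0$ if $a>0$ and in $\Gamma_0$ if $a<0$. The Iwahori factorization gives
$${}^wI_0=\Big(\prod_{a<0,\ w^{-1}a>0}U_a\Big)({}^wI_0\cap I_0).$$
This is (O2) for ${}^wI_0$.

Apply the same factorization over $\kappa((u^{-1}))$ to the preimage of $\mathbf U^-(\kappa)$ in $\mathbf G_0(\kappa[[u^{-1}]])$, and intersect with $\mathbf G_0(\kappa[u^{\pm1}])$. This gives ${}^w\Gamma_0=({}^w\Gamma_0\cap I_0)({}^w\Gamma_0\cap\Gamma_0)$. Taking inverses yields (O2) for ${}^w\Gamma_0$.

Let $J_0=\mathbf T(\kappa)I_0$. The Birkhoff decomposition says that $\Gamma_0\backslash\mathbf G_0(F')/J_0$ is indexed by $\mathcal N_0/\mathbf T(\kappa)$ (see [Fa] or [dCHL, §3]). To deduce (O3), suppose that $wz\in\Gamma_0wI_0$ with $z\in\mathbf T(\kappa)$. Then $z\in({}^{w^{-1}}\Gamma_0)I_0\subset\Gamma_0I_0$. Since $\Gamma_0\cap J_0=1$, we get $z=1$.

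**Step 2: tame descent.** Let $\tau$ generate $\mathrm{Gal}(F'/\breve F)$, and let $\sigma$ be the Frobenius of $F'$ that fixes $u$. Let them act on $\mathbf G_0(F')$ according to the quasi-split inner form $\mathbf G^*$ of $\mathbf G$. This is the natural action composed with pinned automorphisms, so it preserves $I_0$, $\Gamma_0$, $\mathcal N_0$ and the decomposition (4). Let $\breve I,\breve\Gamma,\breve{\mathcal N}\subset\mathbf G^*(\breve F)$ be the groups of $\tau$-fixed points.

We use tame descent [KP, Ch. 12]. The building over $\breve F$ is the $\tau$-fixed part of the building over $F'$, its walls lie in walls over $F'$, and
$$\mathbf G^*(\breve F)_{x,0+}=(\mathbf G_0(F')_{x,0+})^\tau.$$
Take $x$ to be the barycentre of the alcove of $I_0$. It follows that $\breve I$ is the pro-unipotent radical of the Iwahori subgroup of a $\sigma$-stable alcove $\breve C$. Taking fixed points in (4) gives (O1).

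Axiom (O2) passes to fixed points, because the factors of a fixed element are fixed by uniqueness. This holds for every $w\in(\mathcal N_0^{\rm ad})^\tau$. Axiom (O3) passes trivially to subgroups.

**Step 3: the inner twist.** By the classification of inner forms by basic classes [Ko], we have $G=\mathbf G^*(\breve F)^{\sigma'}$ with $\sigma'=\mathrm{Ad}(b)\circ\sigma$. Here $b$ may be any lift of a suitable element of the stabilizer of $\breve C$ in the Iwahori–Weyl group of $\mathbf G^*_{\rm ad}(\breve F)$. By (4) for the adjoint group, we may take $b\in(\mathcal N_0^{\rm ad})^\tau$.

Then $b$ normalizes $\breve I$ and $\breve{\mathcal N}$. It also normalizes $\breve\Gamma$. Indeed ${}^b\breve\Gamma\cap\breve I={}^b(\breve\Gamma\cap\breve I)=1$, so (O2) gives ${}^b\breve\Gamma\subset\breve\Gamma$, and the same applies to $b^{-1}$.

Put $I=\breve I^{\sigma'}$, $\Gamma=\breve\Gamma^{\sigma'}$ and $\mathcal N=\breve{\mathcal N}^{\sigma'}$. By unramified descent and Lang's theorem ([KP, Ch. 9], [R]), $I$ is a pro-$p$ Iwahori subgroup of $G$, and $W(1)$ is the group of $\sigma'$-fixed points in its analogue over $\breve F$. This is (O1). Axioms (O2) and (O3) descend as in Step 2. ∎

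## 4. Proofs of Theorems A, B and C

We use the following known results. The first three are over $k$.

- **(F1)** Simple $H$-modules are finite-dimensional [V2, II]. A nonzero smooth representation $V$ has $V^I\ne0$, and it is admissible if $\dim V^I<\infty$ [Pa].
- **(F2)** An irreducible admissible $V$ is supercuspidal if and only if $V^I$ is supersingular ([OV], [HV]; see [HKV, §3.1]).
- **(F3)** Suppose that a finite-dimensional $H$-module is a sum of joint eigenspaces for the $T_s$, with $s$ simple and coming from $\mathbf G^{\rm sc}$. Suppose that, for each eigenspace and each component of the affine Dynkin diagram, the set of eigenvalues is $\{0,-1\}$. Then the module is supersingular [V2, III, §6].
- **(F4)** Over a field of characteristic zero, $V\mapsto V^I$ is an equivalence $\mathrm{Mod}^I(G)\to\mathrm{Mod}(H)$ ([B, Cor. 3.9], [Mo]).

*Proof of Theorem A.* We use only the existence of an opposite pair. Part 1 is contained in Theorem 2.4.

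Let $\pi(M)\subset\mathcal V(M)$ be the subrepresentation generated by $\mathcal V(M)^I=M$. Then $\pi(M)^I=M$. The restriction map
$$\mathrm{Hom}_G(\pi(M),\pi(M'))\to\mathrm{Hom}_H(M,M')$$
is injective because $M$ generates $\pi(M)$, and surjective because $\pi$ is a functor. This proves part 2.

Let $R=k$ and let $M$ be simple. A nonzero subrepresentation of $\pi(M)$ has nonzero $I$-invariants, so it contains $M$ and equals $\pi(M)$. The rest of part 3 follows from (F1) and (F2). ∎

*Proof of Theorem B.* The Galois action on a connected Dynkin diagram factors through $S_3$, and inner twists become trivial over an unramified extension. So each $\mathbf G_i$ is tame if $p\ge5$.

The group $\tilde G=\mathbf G^{\rm sc}(F)=\prod\mathbf G_i(F_i)$ has an opposite pair, namely the product of pairs for its factors. Let $\tilde I\subset\tilde J$ be its subgroups corresponding to $I\subset J$.

Let $\chi$ be the character of the Hecke algebra of $(\tilde G,\tilde I)$ defined as follows. It is trivial on $\tilde J/\tilde I$. It sends $T_s$ to $-1$ for one chosen simple reflection in each isotropic factor, and to $0$ for all the others. This respects the braid relations and the relation $T_s^2=-T_s$ of the Iwahori–Hecke algebra over $k$.

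We obtain a representation $\pi(\chi)$ of $\tilde G$ with $\pi(\chi)^{\tilde I}=\chi$. The centre of $\tilde G$ lies in $\tilde J$, so it acts trivially. Thus $\pi(\chi)$ is a smooth representation of the image $G'$ of $\tilde G$, which is a closed normal subgroup of $G$.

Let $A$ be the group of elements $\lambda(\varpi)$, with $\lambda$ an $F$-rational central cocharacter. Then $G'A=G'\times A$ is closed in $G$. Moreover $G$ is a finite union of sets $G'A\,\omega I$ with $\ell(\omega)=0$.

Let $V=\mathrm{Ind}_{G'A}^G\pi(\chi)$ be the smooth induction, with $A$ acting trivially. It is nonzero. A function $f\in V^I$ is determined by finitely many values $f(\omega)$, each of which lies in the line $\pi(\chi)^{\tilde I}$. So $V$ is admissible. For simple $s$ coming from $\tilde G$,
$$(T_sf)(\omega)=\sum_{x\in\tilde Is\tilde I/\tilde I}f(\omega x)=\chi(T_{\omega s\omega^{-1}})\,f(\omega).$$
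By (F3), $V^I$ is supersingular.

Choose a nonzero subrepresentation $V'\subset V$ with $\dim V'^I$ minimal. Then $V'^I$ generates an irreducible admissible representation, which is supercuspidal by (F2). ∎

*Proof of Theorem C.* The unit ball of an invariant norm meets $\Pi^I$ in a Hecke-stable lattice.

Conversely, let $M$ be such a lattice, and work over $R=\mathcal O_E$. The representation $\pi(M)[1/p]$ is generated by its invariants $M[1/p]=\Pi^I$. By (F4) it is isomorphic to $\Pi$. It consists of bounded functions $G\to M[1/p]$, so it carries the invariant supremum norm, whose unit ball is $\Pi^0=\Pi\cap\mathcal V(M)$.

By Theorem 2.4, $(\Pi^0)^I=M$. Also $\Pi^0/\varpi_E$ contains $M/\varpi_E$ and embeds in $\mathcal V(M/\varpi_E)$, whose invariants are $M/\varpi_E$. ∎

*Remark.* The preprint [X] states that, for unramified $U(2,1)$, a supersingular representation containing the Steinberg weight never has simple invariants. There "supersingular" means that a spherical operator $T$ acts by $-1$. On that weight $T$ acts as the central element $(T_{s_1}+1)(T_{s_0}+1)+T_{s_0}T_{s_1}$, so supersingularity in the usual sense is $T=0$. The argument of [X] therefore does not apply to our representations.

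## 5. The obstruction over $p$-adic fields

In this section $F/\mathbb Q_p$ is finite, with ramification index $e$, and $G=\mathrm{GL}_n(F)$ with $n\ge3$.

### 5.1. A relation among lattices

**Lemma 5.1.** *Let $d,\nu\geq1$ and suppose that $p^m\ge d\nu p^\nu$. Every function $\mathbb Z_p^d/p^\nu\to\mathbb F_p$ is a sum of functions on $\mathbb Z_p^d$, each of which factors through a linear form $\mathbb Z_p^d\to\mathbb Z/p^m$.*

*Proof.* Let $\mu:(\mathbb Z/p^m)^d\to\mathbb F_p$ have zero pushforward under every linear form. By duality, it suffices to show that its pushforward to $(\mathbb Z/p^\nu)^d$ is zero.

Put $g=\sum_{0\le x_l<p^m}\mu(x)\,y_1^{x_1}\cdots y_d^{x_d}$. The hypothesis says that $g(t^{a_1},\dots,t^{a_d})$ is divisible by $t^{p^m}-1=(t-1)^{p^m}$ for all $a\in\mathbb N^d$. Newton interpolation over $\mathbb F_p[t]$ gives
$$g=\sum_{j\in\mathbb N^d}c_j(t)\prod_{l=1}^d\ \prod_{0\le i<j_l}(y_l-t^i),$$
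where the polynomials $c_j$ are the divided differences
$$c_j(t)=\sum_{0\le a\le j}\frac{g(t^{a_1},\dots,t^{a_d})}{\prod_l\prod_{0\le i\le j_l,\ i\ne a_l}(t^{a_l}-t^i)}.$$

The order of $t^a-t^i$ at $t=1$ is $p^{v_p(a-i)}$. The sum of $p^{v_p(h)}$ over the nonzero classes $h$ modulo $p^\nu$ is less than $\nu p^\nu$. So if all $j_l<p^\nu$, each denominator has order less than $d\nu p^\nu\le p^m$, and hence $c_j(1)=0$.

Setting $t=1$ shows that $g$ lies in the ideal generated by the $(y_l-1)^{p^\nu}=y_l^{p^\nu}-1$. This is the required vanishing. ∎

For a lattice $L$ in $F^n$ or $F^2$, put $\deg L=\log_q\mathrm{vol}(L)$, normalized so that the standard lattice has degree $0$. If $L^+/L^-\cong(\mathcal O/\varpi)^2$, the $q+1$ lattices strictly between $L^-$ and $L^+$ form a *pencil*.

A function $f$ from lattices in $F^n$ to an abelian group is *additive* if, for every pencil,
$$\sum_{L^-\subsetneq L\subsetneq L^+}f(L)=f(L^+)+qf(L^-).$$
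The basic example sends $L$ to its characteristic function $1_L$.

**Proposition 5.2.** *There is an integer $b\geq1$, depending only on $F$, such that for every additive $f$ and every lattice $L_*$,*
$$f(L_*)\in\sum_{\deg L>\deg L_*}\mathbb Zf(L)\ +\ p\sum_{\deg L\ge\deg L_*-b}\mathbb Zf(L).$$

*Proof.* After changing basis and restricting $f$ to lattices $L\oplus\mathcal O^{n-3}$, we may assume that $n=3$ and $L_*=\mathcal O^2\oplus\varpi\mathcal O$. Thus $\deg L_*=-1$.

For $x\in F^2$ and a lattice $\Lambda\subset F^2=F^2\oplus0$, put
$$\mu(x+\Lambda)=f\big(\Lambda+\mathcal O(x,1)\big)-f\big(\Lambda+\varpi\mathcal O(x,1)\big).$$
The two lattices on the right have degrees $\deg\Lambda$ and $\deg\Lambda-1$.

Let $\Lambda'\subset\Lambda$ have index $q$, and consider the pencil with $L^+=\Lambda+\mathcal O(x,1)$ and $L^-=\Lambda'+\varpi\mathcal O(x,1)$. Its members are $\Lambda+\varpi\mathcal O(x,1)$ and the lattices $\Lambda'+\mathcal O(x+y,1)$ for $y\in\Lambda/\Lambda'$. Additivity therefore gives
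$$\sum_{y\in\Lambda/\Lambda'}\mu(x+y+\Lambda')=\mu(x+\Lambda).$$
So $\mu$ extends to a homomorphism on $C_c^\infty(F^2,\mathbb Z)$.

Put $d=2[F:\mathbb Q_p]$. Choose $\nu$ with $p^{\nu-1}\ge d\nu$, and put $m=2\nu-1$. Identify $\Lambda_0=p^{-\nu}\mathcal O^2$, which has degree $2e\nu$, with $\mathbb Z_p^d$.

By trace duality, every $\mathbb Z_p$-linear form on $\Lambda_0$ factors through an $\mathcal O$-linear form $\lambda:\Lambda_0\to\mathcal O$. Modulo $p^m$ it is therefore constant on cosets of $\lambda^{-1}(p^m\mathcal O)$. This lattice contains $p^m\Lambda_0=p^{\nu-1}\mathcal O^2$ and has degree at least $2e\nu-em=e$. Lemma 5.1 now gives
$$1_{\mathcal O^2}=\sum_in_i1_{x_i+\Lambda_i}+ph,$$
where $n_i\in\mathbb Z$, $\deg\Lambda_i\ge1$, and $h\in C_c^\infty(F^2,\mathbb Z)$ is invariant under $p^{\nu-1}\mathcal O^2$.

Apply $\mu$. The left side becomes $f(\mathcal O^3)-f(L_*)$. The sum involves only lattices of degree at least $0$. The term $\mu(h)$ involves only lattices of degree at least $-2e(\nu-1)-1$. So $b=2e(\nu-1)$ works. ∎

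*Example.* For $F=\mathbb Q_2$ such a relation can be checked by hand. With $L=\mathbb Z_2^3$,
$$1_{2L}\equiv1_L+1_{2L+\mathbb Z_2(1,1,1)}+\sum_{\emptyset\ne S\subset\{1,2,3\}}1_{\{x\in L\,:\ \sum_{i\in S}x_i\equiv0\bmod 4\}}\pmod2.\tag{5}$$

### 5.2. Degenerate principal series

Let $c$ be a unit in the coefficient ring. Let $\Pi_c$ be the space of locally constant functions $\varphi$ on $F^n\setminus\{0\}$ with $\varphi(ax)=c^{\,n\operatorname{val}(a)}\varphi(x)$ for $a\in F^\times$. The group acts by
$$(g\varphi)(x)=c^{\operatorname{val}\det g}\varphi(g^{-1}x).$$
Over a field of characteristic zero this is the usual degenerate principal series, which is irreducible when $c^n\ne1,q^n$.

Put $\mathrm{ord}_L(x)=\max\{m:x\in\varpi^mL\}$ and
$$\varphi_L(x)=c^{\,n\,\mathrm{ord}_L(x)-\deg L}.$$
Then $g\varphi_L=\varphi_{gL}$ and $\varphi_{\varpi L}=\varphi_L$. For every pencil,
$$\sum_L\varphi_L=c\,\varphi_{L^+}+(q/c)\,\varphi_{L^-}.\tag{6}$$
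Equivalently, $L\mapsto c^{\,n\,\mathrm{ord}_L(x)}$ is additive. To check this, scale $x$ into $L^+\setminus\varpi L^+$. Both sides of the additivity relation then equal $1+qc^{-n}$ if $x\notin L^-$, and $1+q$ if $x\in L^-$.

Let $(L_j)_{j\in\mathbb Z}$ be the lattice chain fixed by $J$, with $\deg L_j=j$ and $L_0=\mathcal O^n$. Put $\varphi_j=\varphi_{L_j}$ for $j\in\mathbb Z/n$. For $0\le i,j<n$, the function $c^j\varphi_j$ on $L_i\setminus L_{i-1}$ equals $1$ if $j\ge i$ and $c^{-n}$ if $j<i$. So the $\varphi_j$ are linearly independent when $c$ is an indeterminate.

Elements of length zero permute the $\varphi_j$ cyclically. Let $s_j$ be a simple element that moves $L_j$. With $c'=q/c$, equation (6) gives
$$T_{s_i}\varphi_j=q\varphi_j\quad(i\ne j),\qquad T_{s_j}\varphi_j=c\varphi_{j+1}+c'\varphi_{j-1}-\varphi_j.$$
These formulas have coefficients in $\mathbb Z[c,q/c]\cong\mathbb Z[c,c']/(cc'-q)$. By specialization, they define an $H$-module $M(c,c')$, free of rank $n$, over any commutative ring containing elements $c,c'$ with $cc'=q$.

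The module $M(0,0)$ over $k$ is simple, since the $\varphi_j$ have distinct eigencharacters and are permuted transitively. It is supersingular by (F3).

Now suppose that the coefficient ring is a $k$-algebra, and put $V=\mathbf X\otimes_HM(c,c')$. The vector $v=[1]\otimes\varphi_0$ is fixed by $J$. For $i\ne0$ we have $v=(1+T_{s_i})v=\sum_{g\in P_{s_i}/J}gv$, so $v$ is fixed by $P_{s_i}$. Hence it is fixed by $\mathrm{GL}_n(\mathcal O)$.

We may therefore put $v_{gL_0}=gv$. The vectors $v_L$ span $V$. As $G$ is transitive on pencils, they satisfy
$$\sum_Lv_L=c\,v_{L^+}+c'\,v_{L^-}.\tag{7}$$

### 5.3. Proof of Theorem D

**Part 1.** Take the module $M(z,0)$ over the polynomial ring $k[z]$. By (7), the function $L\mapsto z^{\deg L}v_L\in V[1/z]$ is additive. Since $p=0$ in $V$, Proposition 5.2 gives
$$z^av_{L_0}\in z^{a+1}V\quad\text{for some }a\ge0.\tag{8}$$
Put $M=M(z,0)/z^{a+1}$. By (8), the map $M\to\mathbf X\otimes_HM=V/z^{a+1}V$ kills the nonzero element $z^a\varphi_0$.

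Every $H$-linear map from $M$ to the invariants of a smooth representation factors through this map, so it is not injective. If (sur) held, $M\to\mathbf X\otimes_HM$ would be injective.

**Part 2.** Let $c\in E$ with $0<v_p(c)<1/b$. Suppose that $\Pi_c$ has an invariant norm. Then all the $\varphi_L$ have the same norm $\rho>0$. Apply Proposition 5.2 to $L\mapsto c^{\deg L}\varphi_L$ with $L_*=L_0$. This gives
$$\rho\le\max(|c|,\ |p||c|^{-b})\,\rho<\rho,$$
a contradiction.

It remains to show that $\Pi_c$ is locally integral. We do this for all $|q|\le|c|\le1$. Every compact open subgroup is conjugate to some $K\subset\mathrm{GL}_n(\mathcal O)$. Restriction to $L_0\setminus\varpi L_0$ identifies $\Pi_c^K$ with a finite-dimensional space independent of $c$. The matrix entries of the operators $[KgK]$ are Laurent polynomials in $c$.

These entries are bounded, uniformly in $g$, for $c\in\overline{\mathbb Q}_p$ with $|c|=1$, because the supremum norm is then invariant. They are also uniformly bounded for $|c|=|q|$, because integration over $L_0\setminus\varpi L_0$ identifies $\Pi_{q/c}$ with the contragredient of $\Pi_c$. By the maximum principle they are uniformly bounded on the annulus between these circles. So the integral Hecke algebra has bounded image and stabilizes a lattice. ∎

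*Remark.* By (8), $z^aV=z^{a+1}V$. This module is nonzero, since $V$ maps to $\Pi_z$ by $v_L\mapsto\varphi_L$. So $V$ is not $z$-adically separated, and hence $k[G/J]$ is not projective over the Iwahori–Hecke algebra. For $n=3$ and $q=p$ this contradicts the projectivity asserted in the preprint [OSe]. Identity (5) gives a direct check for $\mathbb Q_2$.

## 6. Simple modules over $\mathbb Q_p$

### 6.1. Proof of Theorem E(1)

We show that $V=\mathbf X\otimes_HM(0,0)$ is zero. Otherwise $v_{L_0}\ne0$. Apply an $\mathbb F_p$-linear form to the vectors $v_{L\oplus\mathbb Z_p^{n-3}}$. By (7), we obtain an $\mathbb F_p$-valued function $f$ on degree-zero lattices in $\mathbb Q_p^3$ that sums to zero on every pencil and has $f(L_0)=1$, where now $L_0=\mathbb Z_p^3$.

A function on $\mathbb P^2(\mathbb F_p)$ that sums to zero on every line is given by a form of degree $p-1$. Indeed, such forms have zero line sums and give a space of dimension $\binom{p+1}2$. The incidence matrix has rank $\binom{p+1}2+1$ modulo $p$ [GM], so its kernel also has dimension $\binom{p+1}2$.

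A point $A$ of the plane $\mathbb P(L_0/p)$ corresponds to a lattice $L^+\supset L_0$ of index $p$. The index-$p$ sublattices of $L^+$ are the kernels of the nonzero linear forms $\lambda$ on $L^+/p$. They form a projective plane whose lines are pencils. So $f(\ker\lambda)=Q(\lambda)$ for a form $Q$ of degree $p-1$.

Let $L_0=\ker\lambda_0$. The differential of $Q$ at $\lambda_0$ is an element of $L^+/p$; choose a representative $\xi_A\in L^+$. Euler's identity gives $\lambda_0(\xi_A)=-1$. Hence $p\xi_A$ is a primitive vector of $L_0$ lifting $A$.

Dually, a line $B$ corresponds to a lattice $L^-\subset L_0$ of index $p$. The same construction with dual lattices gives $\eta_B\in(L^-)^\vee$ such that $p\eta_B\in L_0^\vee$ lifts an equation of $B$.

Suppose that $A\in B$. Then $L^-$ and $L^+$ bound a pencil, on which $f$ is given by a unique binary form of degree $p-1$. The differential of this form at $L_0$ is nonzero, so it vanishes at exactly one member $L$ of the pencil. Differentials commute with restriction, so $\xi_A\in L$ and $\eta_B\in L^\vee$. Therefore
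$$\langle p\xi_A,p\eta_B\rangle\equiv0\pmod{p^2}.$$

We have thus lifted all points and lines of $\mathbb P^2(\mathbb F_p)$ to $\mathbb Z/p^2$, preserving incidence. Von Staudt's construction of addition shows that this is impossible, as follows.

Choose coordinates so that $(0,0)$, $(1,1)$ and the two coordinate points at infinity lift to the points with the same names. Joins and intersections are unique for objects that are distinct modulo $p$. So the lines $y=0$ and $y=1$, and the diagonal direction, also have their standard lifts.

From $(j,0)$, the diagonal direction leads to $(j+1,1)$, and then the vertical direction leads to $(j+1,0)$. By induction, the lift of $(j\bmod p,0)$ is $(j,0)$ for every integer $j\ge0$. Taking $j=p$ gives $p=0$ in $\mathbb Z/p^2$, a contradiction. Hence $V=0$.

Finally, let $0<v_p(c)<1$ and $\Lambda=\sum_L\mathcal O_E\varphi_L\subset\Pi_c$. Both $c$ and $p/c$ reduce to zero, so $\Lambda/\varpi_E$ is a quotient of $\mathbf X\otimes_HM(0,0)=0$. Thus $\Lambda=\varpi_E\Lambda$. An invariant norm would be bounded on $\Lambda$, so none exists. ∎

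### 6.2. Proof of Theorem E(2)

**Lemma 6.1.** *Let $x,y,z$ be unipotent automorphisms of a finite-dimensional $k$-vector space, with $xy=yxz$ and with $z$ commuting with $x$ and $y$. Suppose that*
$$(x-1)^{a+1}u=(y-1)^{b+1}u=0,\qquad a+b\le p-2.$$
*Then the ideal $(x-1,z-1)^{a+b+1}$ of $k[x,z]$ kills $u$.*

*Proof.* Put $X=x-1$, $Z=z-1$, $\mathfrak m=(X,Z)$ and $d=a+b+1<p$. For $0\le j<p$,
$$y^ju=\sum_{i\le b}\binom ji(y-1)^iu=\sum_{i\le b}j^ie_i,$$
for vectors $e_i$ independent of $j$, with $e_0=u$. Let $W$ be the $k[X,Z]$-module they generate, and put $e(t)=\sum_it^ie_i$. Let $\lambda$ be a linear form on $\mathfrak m^dW/\mathfrak m^{d+1}W$.

Since $xz^{-j}y^j=y^jx$, the operator $(xz^{-j}-1)^{a+1}$ kills $e(j)$. Moreover $xz^{-j}-1\equiv X-jZ\pmod{\mathfrak m^2}$. So for every monomial $P(X,Z)$ of degree $b$, the polynomial
$$\lambda\big(P\cdot(X-tZ)^{a+1}e(t)\big)\in k[t]$$
vanishes on $\mathbb F_p$. Its degree is at most $d<p$, so it is zero.

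Consider $\Phi(s,t)=\lambda\big((X-sZ)^de(t)\big)$. Expanding $X-sZ=(X-tZ)+(t-s)Z$ and using the previous paragraph shows that $(t-s)^{b+1}$ divides $\Phi$. But $\deg_t\Phi\le b$, so $\Phi=0$.

The coefficients of $\Phi$ are $\pm\binom dl\lambda(X^{d-l}Z^le_i)$, and $d<p$. Hence $\lambda=0$. So $\mathfrak m^dW=\mathfrak m^{d+1}W$, and this is zero because $\mathfrak m$ acts nilpotently. ∎

Let $G=\mathrm{SL}_3(\mathbb Q_p)$, with $I$ the group of integral matrices that are upper unipotent modulo $p$. Let $\phi_i:\mathrm{SL}_2(\mathbb Z_p)\to G$, for $i=0,1,2$, correspond to the simple affine roots. They send $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ to
$$x_0=1+p^{-1}E_{13},\qquad x_1=1+E_{21},\qquad x_2=1+E_{32}.$$
Put $z=1+E_{31}$. The key point is that $\phi_0\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)=1+pE_{31}=z^p$.

Let $1\le a_i\le p-2$ with $a_0+a_1+a_2\equiv0\pmod{p-1}$. The character $\chi_a$ of $H$ sends every $T_s$ to $0$, and sends $T_{\phi_i(\mathrm{diag}(t,t^{-1}))}$ to $\bar t^{\,a_i}$ for $t\in\mathbb Z_p^\times$. These characters are supersingular [V2, III], and we call them *regular*.

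The involution $a_i\mapsto p-1-a_i$ exchanges the sums $p-1$ and $2(p-1)$. If $p\ge11$, the condition $\max a_i\geq3$ is automatic. This proves the last assertion of the theorem.

Suppose now that the sum is $p-1$ and $\max a_i\geq3$. The normalizer of $I$ in $\mathrm{GL}_3(\mathbb Q_p)$ permutes the $\phi_i$ cyclically, so we may assume $a_0\ge3$. Let $v$ be a $\chi_a$-eigenvector in the invariants of a smooth representation. We must show that $v=0$.

Under $\phi_i$, the vector $v$ generates a quotient of a principal series of $\mathrm{SL}_2(\mathbb F_p)$. That principal series has quotient $\mathrm{Sym}^{a_i}$, and the kernel is irreducible and generated by the image of the generator under $T_{s_i}$. So $v$ is the image of a highest weight vector of $\mathrm{Sym}^{a_i}$. With $s_0=\phi_0\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, this gives
$$(x_i-1)^{a_i+1}v=0,\qquad(z^p-1)^{a_0}s_0v=\pm a_0!\,v.\tag{9}$$

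Each pair among the $x_i$ topologically generates a pro-$p$ Heisenberg group. By smoothness, Lemma 6.1 applies to the span of any orbit of such a group.

The commutator of $x_0$ and $x_1$ is $(1+p^{-1}E_{23})^{\pm1}$, and $a_0+a_1\le p-2$. So $v$ is killed by the $(a_0+a_1+1)$-th power of the augmentation ideal of the abelian group $\langle x_0,\ 1+p^{-1}E_{23}\rangle$. Conjugation by $s_0$ carries this group to $\langle z^p,x_1\rangle$.

Likewise, the commutator of $x_0$ and $x_2$ is $(1+p^{-1}E_{12})^{\pm1}$, and $s_0$ carries $\langle x_0,\ 1+p^{-1}E_{12}\rangle$ to $\langle z^p,x_2\rangle$. Therefore
$$(z^p-1,\ x_i-1)^{a_0+a_i+1}\,s_0v=0\qquad(i=1,2).$$

Put $u=(z^p-1)^{a_0-1}s_0v$. Then
$$(x_1-1)^{a_1+2}u=(x_2-1)^{a_2+2}u=0.$$
The commutator of $x_1$ and $x_2$ is $z^{\pm1}$, and $(a_1+1)+(a_2+1)=p+1-a_0\le p-2$. A third application of Lemma 6.1 gives $(z-1)^{p-1}u=0$. By (9),
$$\pm a_0!\,v=(z^p-1)u=(z-1)^pu=0.$$
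So $v=0$. Applying this to the generator of $\mathbf X\otimes_H\chi_a$ completes the proof. ∎
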